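# The Exact Exponent of Deciding Sentences over the Reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sentence over the reals with quantifier blocks of $k_1,\dots,k_\omega$ variables can be decided with an exponent of order $k_1\cdots k_\omega$, by the algorithms of Renegar and of Basu, Pollack, and Roy. The known lower bounds concern either the output size of quantifier elimination or unbounded alternation. They do not show that this product is needed to compute a truth value.

We determine the exponent for every quantifier prefix. Put $E=k_1(k_2+1)\cdots(k_\omega+1)$. First, sentences with $N$ atoms can be decided in time $N^{E}$, up to a factor polynomial in the degree, the coefficient length, and $\log N$. Second, exponent $E-\varepsilon$ for any one prefix, even with linear atoms only, would solve CNF-SAT with $n$ variables and $m$ clauses of unbounded width in time $2^{(1-\delta)n}m^{O(\log n)}$. If $k_1=1$, it would also refute the $E$-Orthogonal Vectors hypothesis. Third, when the blocks may grow, we prove unconditionally that linear sentences of length $L$ with $\omega\ge2$ blocks cannot be decided in nondeterministic time $L^{\omega-\varepsilon}$.

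## 1 Introduction

The decision problem for the first-order theory of the reals asks whether a sentence

$$Q_1\,x_1\in\mathbb R^{k_1}\ \cdots\ Q_\omega\,x_\omega\in\mathbb R^{k_\omega}\quad\varphi(x_1,\dots,x_\omega)\tag{1}$$

is true. Here the quantifiers $Q_i$ alternate and $\varphi$ is a Boolean combination of polynomial equations and inequalities. We call $\mathbf k=(k_1,\dots,k_\omega)$ the *type* of the sentence. The problem is decidable by Tarski's theorem [27], and it is the standard general tool for exact questions in geometry, optimization, and verification.

Following work of Collins [6], Grigoriev [13], and Renegar [22], Basu, Pollack, and Roy [2] decided (1) with

$$s^{(k_1+1)\cdots(k_\omega+1)}\;d^{\,O(k_1)\cdots O(k_\omega)}\tag{2}$$

arithmetic operations, where $\varphi$ contains $s$ polynomials of degree at most $d$. The exponents are products because each eliminated block raises the number of polynomials to a power. A decision procedure, however, outputs one bit and need not write down any intermediate formula. It is therefore not clear that the product belongs to the problem rather than to the method.

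We show that it belongs to the problem, and that the correct exponent in the number of atoms is

$$E(\mathbf k)=k_1\prod_{i=2}^{\omega}(k_i+1).$$

| Prefix | Exponent of $s$ in (2) | Exact exponent | Hypothesis for the lower bound |
|---|---|---|---|
| $\exists^k$ | $k+1$ | $k$ | OV |
| $\exists\,\forall^{\ell}$ | $2(\ell+1)$ | $\ell+1$ | OV |
| $v$ alternating variables | $2^v$ | $2^{v-1}$ | OV |
| $\exists^k\forall^\ell$ | $(k+1)(\ell+1)$ | $k(\ell+1)$ | CNF |
| any type $\mathbf k$ | $\prod_i(k_i+1)$ | $E(\mathbf k)$ | CNF |

*Table 1: Exponents for a fixed prefix and bounded degree. The upper bounds are Theorem 2 and the lower bounds are Theorem 7. The hypotheses are stated in Sec. 2.*

**Earlier Work on the Problem.** Fischer and Rabin [10] proved that the theory of real addition needs exponential time, and Berman [4] found its complexity in terms of alternating machines. Both results use unboundedly many alternations. Fürer [12] adapted the method of Fischer and Rabin to Presburger arithmetic with bounded alternation. Sontag [24] showed that linear sentences over the reals with $\omega$ blocks are complete for the $\omega$-th level of the polynomial hierarchy. For nonlinear sentences, the first two levels were recently placed in the counting hierarchy [18, 20]. None of these results determines the exponent for a given prefix.

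The closest lower bounds are those of Davenport and Heintz [9], Weispfenning [28], and Brown and Davenport [5]; see also [1]. They give short formulas whose quantifier-free equivalents are doubly exponentially long. We use their idea of letting alternation share one subformula among several uses. These bounds concern output size, so they do not apply to the decision problem. For a single block, the lower bound in Table 1 is a routine use of the split-and-list method [21, 29]. We know of no earlier tight bound for general prefixes.

Our algorithm builds on Weispfenning's virtual substitution [28], with roots named by Thom encodings as in Košta and Sturm [16].

**Results and Organization.**

- We decide sentences of any fixed type with exponent $E$ (Sec. 3).
- We show that a block of $\ell$ variables multiplies by $\ell+1$ the number of digits that a short linear formula can read from a real number (Sec. 4).
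- We prove that $E$ is conditionally optimal for every type, already for linear sentences. The product is also needed in the dependence on the degree (Sec. 5).
- For $\omega$ blocks of growing size, we give a conditional lower bound of $2^{v^{\omega-\varepsilon}}$ in the number $v$ of variables and an unconditional one of $L^{\omega-\varepsilon}$ in the length $L$ (Sec. 6).

## 2 Preliminaries

**Sentences and Their Parameters.** An *atom* is $P\bowtie0$, where $P$ is an integer polynomial and $\bowtie$ is one of $<,\le,=,\ne,\ge,>$. Rational coefficients stand for the atom obtained by clearing denominators. We absorb negations into the atoms, so the matrix $\varphi$ is a formula with binary connectives $\wedge,\vee$.

We write $N$ for the number of occurrences of atoms, $s\le N$ for the number of polynomials, $d$ for their maximal degree, and $\tau$ for the bit length of their coefficients. We put $v=k_1+\dots+k_\omega$ and note that $v\le E$. A sentence is *linear* if $d=1$. Polynomials are given densely, except in Sec. 6. By negating the sentence, we may assume $Q_1=\exists$. Algorithms run on a word RAM with logarithmic word size, and logarithms are binary.

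**Hypotheses.** The Exponential Time Hypothesis and its strong form for bounded clause width were refuted in 2026; see [19] for an account. We use neither.

In $K$-Orthogonal Vectors ($K$-OV), we are given $K$ lists of $B$ vectors in $\{0,1\}^D$. We ask whether one vector can be chosen from each list so that no coordinate is $1$ in all of them. Below, $n$ and $m\ge2$ denote the numbers of variables and clauses of a CNF formula of arbitrary width.

- **OV** (see [17]). For no $K\ge2$ and $\varepsilon>0$ can $K$-OV be solved in time $B^{K-\varepsilon}D^{O(1)}$.
- **CNF.** For no $\delta>0$ can CNF-SAT be solved in time $2^{(1-\delta)n}m^{O(\log n)}$.
- **SH** [25]. For no $\varepsilon>0$ can CNF-SAT on inputs of length $L$ be solved in time $O(2^{L^{1-\varepsilon}})$.

Cygan et al. [8] state the second hypothesis with the factor $m^{O(1)}$. That version remains open [19] and implies OV [29]. Our version is formally a stronger assumption. It holds as soon as formulas with at most $2^{\sqrt n}$ clauses, for instance polynomially many, require time $2^{(1-o(1))n}$.

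**Known Results in Fixed Dimension.**

**Fact 1** ([6]; [3, Chapters 10–14]). *For a fixed total number of variables, the following take polynomial time:*

1. *eliminating the quantifiers of a formula;*
2. *listing the sign vectors taken by a list of polynomials;*
3. *isolating and comparing real roots of univariate polynomials, and finding the signs at and between these roots.*

We also use Thom's lemma [3, Chapter 2]: distinct real roots of a nonzero univariate polynomial give different sign vectors to its derivatives.

## 3 An Algorithm with Exponent $E$

**Theorem 2.** *For every fixed type $\mathbf k$, sentences of that type can be decided in time*
$$N\,s^{E(\mathbf k)-1}\,(d+\tau+\log N)^{O(1)}.$$

The proof takes up the rest of this section. Let $\lambda\le(d+\tau)^{O(1)}$ bound the bit length of each polynomial. We write $\Gamma$ for any factor $(\lambda+\log N)^{O(1)}$. An *$(N,s)$-formula* is a quantifier-free formula with at most $N$ atoms over at most $s$ polynomials.

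**Lemma 3.** *Let $\varphi(x,y)$ be an $(N,s)$-formula in at most $v$ variables, where $y$ is a single variable. In time $Ns\Gamma$, one can compute at most $s\Gamma$ formulas $\varphi_t(x)$ with $\exists y\,\varphi\equiv\bigvee_t\varphi_t$. Each is an $(N\Gamma,s\Gamma)$-formula whose polynomials have bit length $\lambda^{O(1)}$.*

*Proof.* For each polynomial $P$ of $\varphi$, list the sign vectors taken by $(P,\partial_yP,\dots,\partial_y^dP)$ that start with $0$ but are not identically $0$. Each gives a conjunction $R(x,y)$ of sign conditions. There are at most $s\Gamma$ such conjunctions in total.

For fixed $x$, each $R$ has at most one solution $y$, by Thom's lemma. Every real root of a nonzero $P(x,\cdot)$ solves some $R$.

For each of the at most $6s$ different atoms $\alpha(x,y)$, define

$$\begin{aligned}
\alpha^{-\infty}&:\quad \exists z\,\forall y\ (y<z\to\alpha(x,y)),\\
\alpha^{R}&:\quad \exists y\ (R(x,y)\wedge\alpha(x,y)),\\
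\alpha^{R+}&:\quad \exists y\,\exists z\,\forall y'\ \big(R(x,y)\wedge y<z\wedge(y<y'<z\to\alpha(x,y'))\big).
\end{aligned}$$

By Fact 1, each has a quantifier-free equivalent computable in time $\lambda^{O(1)}$. For $t\in\{-\infty,R,R+\}$, let $\varphi_t$ arise from $\varphi$ by replacing every atom $\alpha$ with this equivalent of $\alpha^t$.

Fix $x$. Then $\varphi_{-\infty}$ is the value of $\varphi$ for all sufficiently negative $y$. If $R$ has no solution, all $\alpha^R$ and $\alpha^{R+}$ are false, and hence so are $\varphi_R$ and $\varphi_{R+}$. If $R$ has the solution $\xi$, then $\varphi_R$ is the value of $\varphi$ at $\xi$, and $\varphi_{R+}$ is its value immediately to the right of $\xi$.

The roots of the nonzero polynomials $P(x,\cdot)$ cut the line into points and open intervals on which $\varphi$ is constant. Each of these pieces is tested by some $\varphi_t$. ∎

**Lemma 4.** *For an $(N,s)$-formula $\varphi(y)$ in one variable, $\exists y\,\varphi$ can be decided in time $N\Gamma$.*

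*Proof idea.* We halve the sorted list of roots recursively and discard the atoms that are constant on the current part. The details are in Appendix A.1.

*Proof of Theorem 2.* To eliminate an existential block of $k$ variables, apply Lemma 3 variable by variable, to each disjunct separately. This gives $s^k\Gamma$ disjuncts, each an $(N\Gamma,s\Gamma)$-formula. Their disjunction is an $(Ns^k\Gamma,s^{k+1}\Gamma)$-formula, computed in time $Ns^k\Gamma$. A universal block is treated by negating before and after. There are at most $v$ rounds, so all bit lengths remain $\lambda^{O(1)}$.

An $(Ns^{a-1}\Gamma,s^a\Gamma)$-formula thus becomes an $(Ns^{a(k+1)-1}\Gamma,s^{a(k+1)}\Gamma)$-formula. After the blocks $\omega,\dots,2$, we have an $(Ns^{e-1}\Gamma,s^e\Gamma)$-formula, where $e=\prod_{i\ge2}(k_i+1)$.

Now eliminate only $k_1-1$ variables of the first block. This leaves $s^{e(k_1-1)}\Gamma$ univariate formulas with $Ns^{e-1}\Gamma$ atoms each. Lemma 4 decides all of them in time $Ns^{ek_1-1}\Gamma$, which also bounds the earlier steps. ∎

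## 4 Reading Digits with a Given Quantifier Prefix

The lower bounds need formulas that gain the full factor $\ell+1$ from a block of $\ell$ variables. In particular, no variable can be spent on selecting a subformula.

Let $U=[0,1)$. A *bounded formula of type* $(\ell_1,\dots,\ell_r)$ is a prenex formula with linear atoms and $r\ge0$ alternating blocks of these sizes, whose quantified variables range over $U$. It is *universal* or *existential* according to its first quantifier. For $r=0$ it counts as both.

**Lemma 5.** *Let $\Psi_0,\dots,\Psi_{t-1}$ be universal bounded formulas of one type, with $a$ atoms in total.*

1. *Their conjunction is equivalent to a universal bounded formula of that type with at most $a+2t$ atoms. Dually, the same holds for disjunctions of existential formulas.*
2. *If the type is $(k_2,\dots,k_\omega)$ and the free variables are $x\in\mathbb R^{k_1}$, then $\exists x\in[0,H)^{k_1}\bigwedge_j\Psi_j$ is equivalent to a linear sentence of type $\mathbf k$ with at most $a+2t+2v$ atoms.*

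*Proof.* The first claim is trivial for $r=0$. Otherwise, rename variables so that $\Psi_j=\forall z\,\Pi\,\psi_j(z)$, where $z$ is the first variable and $\Pi$ is the rest of the prefix. Consider

$$\forall z\ \Pi\ \bigwedge_{j=0}^{t-1}\big(tz<j\ \vee\ tz\ge j+1\ \vee\ \psi_j(tz-j)\big).$$

For each $z\in U$, exactly one $j$ satisfies $j\le tz<j+1$. The matrix is then equivalent to $\psi_j(tz-j)$ for all values of the other variables. As $z$ runs through $[j/t,(j+1)/t)$, the number $tz-j$ runs through $U$. So the formula is equivalent to $\bigwedge_j\Psi_j$.

For the second claim, apply the first and move the range conditions into the matrix, from the innermost block outwards. An existential block contributes a conjunct and a universal block contributes a premise. This costs two atoms per variable. ∎

Fix $B\ge2$. A *box with $e$ digits* is a set
$$A=\Big\{\sum_{i<e}a_iB^i:\ a_i\in A_i\Big\},\qquad A_0,\dots,A_{e-1}\subseteq\{0,\dots,B-1\}.$$
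We write $Z$ for the full box $\{0,\dots,B^e-1\}$.

**Lemma 6.** *Let $e=\prod_{i=1}^r(\ell_i+1)$ and $H=B^e$, and let $A$ be a box with $e$ digits. There are universal bounded formulas $\mathrm{In}_A(u)$ and $\mathrm{Out}_A(u)$ of type $(\ell_1,\dots,\ell_r)$ such that, for all real $u\in[0,H)$,*
$$\mathrm{In}_A(u)\iff u\in A,\qquad \mathrm{Out}_A(u)\iff u\notin A.$$
*They have at most $e^2(B+6)$ atoms and coefficients of $O(\log H)$ bits. They can be constructed in time $B(\log H)^{O(1)}$.*

*Proof.* For $r=0$, let $\mathrm{In}_A$ be $\bigvee_{a\in A_0}u=a$, or a false atom if $A_0$ is empty. Let $\mathrm{Out}_A$ be its negation.

For $r\ge1$, put $\ell=\ell_1$ and $G=B^{e/(\ell+1)}$. Let $\mathrm{In}'$ and $\mathrm{Out}'$ denote the formulas for the type $(\ell_2,\dots,\ell_r)$, which are correct on $[0,G)$. Let $Z'=\{0,\dots,G-1\}$. Grouping the digits gives boxes $A^{(0)},\dots,A^{(\ell)}\subseteq Z'$ with
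$$A=\Big\{\sum_{j=0}^{\ell}G^jy_j:\ y_j\in A^{(j)}\Big\}.$$

For new variables $\eta\in U^\ell$, define the linear terms
$$y_j=G\eta_j\quad(1\le j\le\ell),\qquad y_0=u-\sum_{j=1}^{\ell}G^jy_j .$$
Thus $\ell$ variables give $\ell+1$ terms. For $u\in[0,H)$, exactly one $\eta$ makes $y_1,\dots,y_\ell$ integers and $0\le y_0<G$: these integers must be the base-$G$ digits of $\lfloor u/G\rfloor$. For this $\eta$, we have $u\in A$ if and only if $y_j\in A^{(j)}$ for all $j$. Hence

$$u\in A\iff\exists\eta\ \Big[0\le y_0<G\ \wedge\ \bigwedge_{j=0}^{\ell}\mathrm{In}'_{A^{(j)}}(y_j)\Big],\tag{3}$$

$$u\notin A\iff\bigvee_{i=0}^{\ell}\exists\eta\ \Big[0\le y_0<G\ \wedge\ \bigwedge_{j=1}^{\ell}\mathrm{In}'_{Z'}(y_j)\ \wedge\ \mathrm{Out}'_{A^{(i)}}(y_i)\Big].\tag{4}$$

Each bracket contains $\ell+1$ universal formulas, which we merge by Lemma 5. We then merge the disjunction in (4) by the dual statement. Both right-hand sides become existential bounded formulas of type $(\ell_1,\dots,\ell_r)$. Let $\mathrm{Out}_A$ be the negation of the one from (3), and $\mathrm{In}_A$ the negation of the one from (4).

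If the inner formulas have at most $a'$ atoms, the new ones have at most
$$a=(\ell+1)\big((\ell+1)(a'+2)+4\big)\le(\ell+1)^2(a'+4)$$
atoms. So $a+6\le(\ell+1)^2(a'+6)$, and the bound $e^2(B+6)$ follows by induction.

Apart from the substitutions $z\mapsto tz-j$, all coefficients are at most $H$ in absolute value. Each variable undergoes at most two such substitutions, with $t\le e\le\log H$. This gives the bounds on the coefficients and on the time. ∎

## 5 Hardness for Every Fixed Prefix

The case $E=1$ is trivial, since the input has to be read.

**Theorem 7.** *Fix a type $\mathbf k$ with $E=E(\mathbf k)\ge2$, and let $0<\varepsilon\le1$. Suppose that linear sentences of type $\mathbf k$ can be decided in time $N^{E-\varepsilon}\tau^{O(1)}$. Then:*

1. *If $k_1=1$ or $\omega=1$, then $E$-OV can be solved in time $B^{E-\varepsilon/2}D^{O(1)}$.*
2. *For every such type, CNF-SAT can be solved in time $2^{(1-\varepsilon/(2E))n}\,m^{O(\log n)}$.*

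*Consequently, under the hypothesis CNF, the exponent of Theorem 2 is optimal for every type.*

Throughout this section, $e=E/k_1$, and we apply Lemma 6 to the type $(k_2,\dots,k_\omega)$.

*Proof of Theorem 7(1).* Number the lists by $0,\dots,E-1$ and the vectors of each list by $0,\dots,B-1$. For a coordinate $c$, let $A_{c,i}$ be the set of indices of the vectors in list $i$ that have a $1$ in coordinate $c$.

If $k_1=1$, then $e=E$. Let $A_c$ be the box with digit sets $A_{c,0},\dots,A_{c,E-1}$. The instance has a solution if and only if
$$\exists x\in[0,H)\quad\mathrm{In}_Z(x)\wedge\bigwedge_c\mathrm{Out}_{A_c}(x).$$

If $\omega=1$, the formulas of Lemma 6 are quantifier-free, and we use
$$\exists x\in[0,B)^E\quad\bigwedge_i\mathrm{In}_Z(x_i)\wedge\bigwedge_c\bigvee_i\mathrm{Out}_{A_{c,i}}(x_i).$$

In both cases, Lemma 5 gives a sentence of type $\mathbf k$ with $N=O(BD)$ and $\tau=O(\log(BD))$. The assumed algorithm decides it within the claimed time. ∎

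For $k_1>1$, a constraint may involve several variables of the first block, but the remaining blocks can decompose only one number. We therefore store truth values in residues modulo small primes, an encoding that goes back to Stockmeyer and Meyer [26]. One integrality test on one linear form then reads residues of several variables at once.

**Lemma 8.** *Let $F$ be a CNF formula with $n$ variables and $m$ clauses of width at most $w$, where $1\le w\le n$ and $n$ exceeds an absolute constant. Let $b=\lceil2\log n\rceil$, and let $\mathbf k$ be any type. One can construct a linear sentence of type $\mathbf k$ that is true if and only if $F$ is satisfiable and has at most*
$$2^{(1+1/b)\,n/E}\cdot E^2\,m\,n^{O(w)}$$
*atoms. The coefficient length and the time per atom are polynomial in $n$, $E$, and $\log m$.*

*Proof.* We may assume that no clause is empty. Split the variables of $F$ into $g=\lceil n/b\rceil$ groups of size at most $b$. Choose distinct primes $p_1,\dots,p_g$ between $2^b$ and $2^{b+1}$. They exist for large $n$ by Chebyshev's estimates, and they satisfy $n^2<p_i<4n^2$.

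Assign each group $i$ to a variable $x_{j(i)}$ of the first block, so that every variable receives at most $h=\lceil g/k_1\rceil$ groups. Put
$$B=2^{\lceil(b+1)h/e\rceil},\qquad H=B^e .$$
Then $H\ge2^{(b+1)h}\ge2n^2$. Since $h\le n/(bk_1)+2$, we also have
$$B\le2^{(1+1/b)n/E}\cdot O(n^4).\tag{5}$$

An integer point $x\in[0,H)^{k_1}$ encodes an assignment: group $i$ takes its values from the low-order bits of the residue $x_{j(i)}\bmod p_i$. The primes assigned to one variable have product at most $H$. By the Chinese remainder theorem, every assignment is encoded by some point.

Consider a clause, and let $S$ be the set of groups that it meets. For every tuple $a=(a_i)_{i\in S}$ of residues $0\le a_i<p_i$ that falsifies the clause, form
$$\Lambda_{S,a}(x)=\sum_{i\in S}\frac{x_{j(i)}+p_i-a_i}{p_i}.$$
For $x\in[0,H)^{k_1}$, we have $0\le\Lambda_{S,a}(x)<n(H/n^2+1)\le H$, so Lemma 6 applies to this value.

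Let $x$ be integral and put $q=\prod_{i\in S}p_i$. Modulo $p_i$, the integer $q\Lambda_{S,a}(x)$ is congruent to $(q/p_i)(x_{j(i)}-a_i)$, and $q/p_i$ is invertible. Thus $\Lambda_{S,a}(x)$ is an integer if and only if $x_{j(i)}\equiv a_i\pmod{p_i}$ for all $i\in S$.

It follows that $F$ is satisfiable if and only if
$$\exists x\in[0,H)^{k_1}\quad\bigwedge_{j=1}^{k_1}\mathrm{In}_Z(x_j)\ \wedge\ \bigwedge_{(S,a)}\mathrm{Out}_Z\big(\Lambda_{S,a}(x)\big).$$
There are at most $k_1+m(4n^2)^w$ conjuncts, each with at most $e^2(B+6)$ atoms. Lemma 5 and (5) give the bound on the number of atoms. Merging and clearing the denominators $q$ add $O(w\log n+\log m+\log E)$ bits to the coefficients. ∎

Wide clauses are removed by Schuler's branching rule [23]. We prove the form that we need in Appendix A.2.

**Lemma 9.** *Let $1/2\le\gamma\le1$ and $w=2\lceil\log(m+1)\rceil+2$. Given a CNF formula $F$ with $n$ variables and $m$ clauses, one can compute in time $2^{\gamma n}(nm)^{O(1)}$ a list of formulas $F_i$ such that $F$ is satisfiable if and only if some $F_i$ is. Each $F_i$ has $n_i\le n$ variables and at most $m$ clauses, all of width at most $w$. Moreover, $\sum_i2^{\gamma n_i}\le2^{\gamma n+1}$.*

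*Proof of Theorem 7(2).* Apply Lemma 9 with $\gamma=1-\varepsilon/(2E)$. If $n_i$ is below a suitable constant, decide $F_i$ by exhaustive search. Otherwise, the parameter $b$ that Lemma 8 uses for $F_i$ satisfies $(1+1/b)(1-\varepsilon/E)\le\gamma$.

Since $E-\varepsilon\ge1$, we can construct and decide the sentence for $F_i$ in time $2^{\gamma n_i}m^{O(1)}n^{O(w)}$. Summing over $i$ and using $n^{O(w)}=m^{O(\log n)}$ proves the claim. ∎

The same construction shows that the second factor in (2) also needs a product in its exponent.

**Corollary 10.** *Assume CNF, and fix a type with $E>v+2$. No algorithm decides the sentences of this type in time $N^{O(1)}d^{\alpha}\tau^{\beta}$ with $\alpha,\beta\ge0$ and $\alpha+\beta<E$.*

*Proof.* In the base case of Lemma 6, use the single atom $\prod_{a\in A_0}(u-a)=0$ and its negation. The rest of that proof, and Lemma 5, apply unchanged to such atoms.

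The sentence of Lemma 8 now has $N\le m\,n^{O(w)}$ atoms. Each polynomial is a product of at most $B$ linear forms, so $d\le B$ and $\tau\le B(n\log m)^{O(1)}$. Multiplying in one factor at a time gives its dense representation in time $B^{v+2}(n\log m)^{O(1)}$.

With $\mu=\max(\alpha+\beta,v+2)<E$, the sentence is therefore constructed and decided in time $B^\mu m^{O(1)}n^{O(w)}$. By (5), the proof of Theorem 7(2) applies with $\varepsilon=\min(1,E-\mu)$ and contradicts CNF. ∎

## 6 Blocks of Growing Size

We now fix only the number $\omega$ of blocks. Polynomials are written as lists of their nonzero terms, and $L$ denotes the bit length of the sentence. For bounded degree and $L=v^{O(1)}$, the algorithms of [2, 22] take time $2^{O(v^\omega\log v)}$. The power $\omega$ cannot be lowered.

**Corollary 11.** *Assume SH, and let $\omega\ge1$ and $\varepsilon>0$. No algorithm decides linear sentences with $\omega$ blocks and $v$ variables in time $2^{O(v^{\omega-\varepsilon})}L^{O(1)}$.*

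*Proof.* We may assume $\varepsilon<1$. Apply Lemma 8 to a 3-CNF formula, with $k_1=\dots=k_\omega=\lceil n^{1/\omega}\rceil$. Then $n\le E=O(n)$, so the sentence is constructed in polynomial time. It has $v=O(n^{1/\omega})$ variables. Such an algorithm would thus solve 3-SAT in time $2^{O(n^{1-\varepsilon/\omega})}$, which contradicts SH [19, Section 2]. ∎

The sentences in this proof are long only because they list the clauses. If a small circuit describes the clauses instead, we obtain a lower bound that needs no hypothesis.

**Theorem 12.** *Let $\omega\ge2$ and $\varepsilon>0$. The set of true linear sentences with $\omega$ blocks, the first one existential, is not in $\mathsf{NTIME}(L^{\omega-\varepsilon})$.*

We state this for multitape Turing machines. It extends to the word RAM, which they simulate nondeterministically with polylogarithmic overhead [14]. In particular, the $\exists\forall$ fragment of linear real arithmetic, which is $\Sigma_2^p$-complete [24], has no algorithm running in time $L^{2-\varepsilon}$.

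*Proof idea.* The first block consists of about $n$ reals that hold about $n^{\omega-1}$ bits each. The other blocks read any one of these bits with a formula of length about $n$, by iterating the doubling map in the manner of [5, 9]. (Reading bits from a real number by alternation also appears in [15].) A sentence of length about $n$ can then express a nondeterministic computation of length $n^\omega$, and the time hierarchy theorem applies. The full proof is in Appendix A.3.

## 7 Discussion

We have determined, under the hypothesis CNF, the exponent of the decision problem over the reals in the number of atoms, for every quantifier prefix. It is the same for linear sentences and for sentences of any bounded degree.

Three questions remain. For $k_1>1$ and $\omega>1$, can Theorem 7 be based on OV alone? What is the exact exponent of the degree? Corollary 10 matches (2) only up to a constant factor per block. Finally, Theorem 12 says nothing for $\omega=1$. Does the existential theory of the reals unconditionally require time $L^{1+\varepsilon}$ for some $\varepsilon>0$?

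## References

1. S. Basu. Algorithms in real algebraic geometry: a survey. arXiv:1409.1534, 2014.
2. S. Basu, R. Pollack, M.-F. Roy. On the combinatorial and algebraic complexity of quantifier elimination. *J. ACM* 43, 1996.
3. S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*, 2nd ed. Springer, 2006.
4. L. Berman. The complexity of logical theories. *Theoret. Comput. Sci.* 11, 1980.
5. C. W. Brown, J. H. Davenport. The complexity of quantifier elimination and cylindrical algebraic decomposition. *ISSAC*, 2007.
6. G. E. Collins. Quantifier elimination for real closed fields by cylindrical algebraic decomposition. *LNCS* 33, 1975.
7. S. A. Cook. A hierarchy for nondeterministic time complexity. *J. Comput. Syst. Sci.* 7, 1973.
8. M. Cygan et al. On problems as hard as CNF-SAT. *ACM Trans. Algorithms* 12, 2016.
9. J. H. Davenport, J. Heintz. Real quantifier elimination is doubly exponential. *J. Symb. Comput.* 5, 1988.
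10. M. J. Fischer, M. O. Rabin. Super-exponential complexity of Presburger arithmetic. *SIAM-AMS Proc.* 7, 1974.
11. L. Fortnow, R. Lipton, D. van Melkebeek, A. Viglas. Time-space lower bounds for satisfiability. *J. ACM* 52, 2005.
12. M. Fürer. The complexity of Presburger arithmetic with bounded quantifier alternation depth. *Theoret. Comput. Sci.* 18, 1982.
13. D. Grigoriev. Complexity of deciding Tarski algebra. *J. Symb. Comput.* 5, 1988.
14. Y. Gurevich, S. Shelah. Nearly linear time. *Logic at Botik*, 1989.
15. P. Hrubeš. On the complexity of computing a random Boolean function over the reals. ECCC TR19-036.
16. M. Košta, T. Sturm. A generalized framework for virtual substitution. arXiv:1501.05826, 2015.
17. M. Lampis, Y. Lu. The fine-grained complexity of bounded-variable first-order queries revisited. arXiv:2612.20017, 2026.
18. A. Meiburg. $\exists\mathbb R\subseteq\mathsf{CH}$. arXiv:2610.10514, 2026.
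19. MIT Hardness Group, J. Brunner, E. D. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li, J. Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.
20. OpenAI. Existential–universal real sentences in the counting hierarchy. Preprint, 2026.
21. M. Pătraşcu, R. Williams. On the possibility of faster SAT algorithms. *SODA*, 2010.
22. J. Renegar. On the computational complexity and geometry of the first-order theory of the reals, I–III. *J. Symb. Comput.* 13, 1992.
23. R. Schuler. An algorithm for the satisfiability problem of formulas in conjunctive normal form. *J. Algorithms* 54, 2005.
24. E. D. Sontag. Real addition and the polynomial hierarchy. *Inf. Process. Lett.* 20, 1985.
25. R. E. Stearns, H. B. Hunt III. Power indices and easier hard problems. *Math. Systems Theory* 23, 1990.
26. L. J. Stockmeyer, A. R. Meyer. Word problems requiring exponential time. *STOC*, 1973.
27. A. Tarski. *A Decision Method for Elementary Algebra and Geometry*. Univ. of California Press, 1951.
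28. V. Weispfenning. The complexity of linear problems in fields. *J. Symb. Comput.* 5, 1988.
29. R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. *Theoret. Comput. Sci.* 348, 2005.
30. R. Williams. Nonuniform ACC circuit lower bounds. *J. ACM* 61, 2014.

## A Deferred Proofs

### A.1 Proofs for Section 3

*Proof of Lemma 4.* Sort the real roots of the nonzero polynomials of $\varphi$. They cut the line into $M\le s\Gamma$ points and open intervals, which we number from left to right. The value of an atom changes at most $2d$ times along this sequence. We compute all these changes by Fact 1. Counted over all occurrences of atoms, their number is $C\le N\Gamma$.

The following recursive procedure receives a range $I$ of consecutive cells and a formula that agrees with $\varphi$ on $I$. It replaces every atom that is constant on $I$ by its value and propagates the constants. If the result is a constant, it returns this constant. Otherwise, it passes the simplified formula to both halves of $I$ and returns the disjunction of the answers. Started on all cells, the procedure decides $\exists y\,\varphi$. Its depth is $O(\log M)$, because all atoms are constant on a single cell.

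A call takes time $\Gamma$ per atom received. Every atom of the simplified formula changes its value between two cells of $I$. The ranges at one depth are disjoint, so their simplified formulas have at most $C$ atoms in total. The running time is therefore $(N+C\log M)\Gamma$, which is $N\Gamma$. ∎

### A.2 Proofs for Section 5

*Proof of Lemma 9.* We may assume that no clause mentions a variable twice. While some clause has more than $w$ literals, branch on its first $w$ literals. In the first branch, replace the clause by their disjunction. In the second branch, set all of them to false and simplify. The current formula is satisfiable if and only if one of the two branches is. The formulas $F_i$ are the leaves of this tree.

A first branch reduces the number of wide clauses, and a second branch does not increase it. So every path has at most $m$ first branches. A leaf reached through $j$ second branches has $n-jw$ variables.

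The paths to the leaves form a prefix-free set. Padding each to exactly $m$ first branches shows that there are at most $\binom{m+j}{j}\le(m+1)^j$ leaves for a given $j$. Since $\gamma w\ge\log(m+1)+1$,
$$\sum_i2^{\gamma n_i}\le\sum_{j\ge0}(m+1)^j\,2^{\gamma(n-jw)}\le2^{\gamma n}\sum_{j\ge0}2^{-j}=2^{\gamma n+1}.$$
This also bounds the number of leaves, and each node of the tree takes polynomial time. ∎

### A.3 Proofs for Section 6

We write $\tilde O$ to hide polylogarithmic factors, and we use the following form of the Cook–Levin theorem.

**Fact 13** ([11]; see [30, Theorem 2.2]). *Every language in $\mathsf{NTIME}(n)$ reduces to 3-SAT by formulas with $\tilde O(n)$ variables and clauses. Given $i$ in binary and random access to the input, the $i$-th clause can be computed in polylogarithmic time.*

*Proof of Theorem 12.* We may assume $\varepsilon<1$. By the nondeterministic time hierarchy theorem [7], there is a language
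$$X\in\mathsf{NTIME}(n^\omega)\setminus\mathsf{NTIME}(n^{\omega-\varepsilon/2}).$$
We reduce $X$ in time $\tilde O(n)$ to linear sentences with $\omega$ blocks, the first one existential. An algorithm for these sentences in nondeterministic time $L^{\omega-\varepsilon}$ would then put $X$ in $\mathsf{NTIME}(n^{\omega-\varepsilon/2})$, a contradiction.

*The formula and its circuit.* Pad an input $z$ of length $n$ to length $n^\omega$ and apply Fact 13. This gives a 3-CNF formula $F_z$ with $\tilde O(n^\omega)$ variables that is satisfiable if and only if $z\in X$.

Each access of the clause algorithm to the padded input is simulated by a multiplexer with $\tilde O(n)$ gates. Its other steps take polylogarithmically many gates. In time $\tilde O(n)$, we thus obtain a Boolean circuit $C_z$ of size $\tilde O(n)$ whose outputs, over all its inputs, are exactly the clauses of $F_z$. Indices out of range are mapped to the first clause.

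Choose a power of two $k=\tilde O(n)$ such that $k^\omega$ is at least the number of variables. Write each variable index as a pair $(j,q)$ with $0\le j<k$ and $0\le q<k^{\omega-1}$.

Let $T:U\to U$ be the map $a\mapsto2a\bmod1$. A point $x\in U^k$ encodes the assignment in which the variable $(j,q)$ is true if and only if $T^q(x_j)\ge1/2$. This condition reads the $(q+1)$-st binary digit of $x_j$, so every assignment is encoded by some point.

*Iterating $T$.* For $1\le r\le\omega-1$, we construct a linear formula $\Theta_r(a,b,q)$ whose prenex form has $r$ blocks, the first one existential. For $a\in U$, $b\in\mathbb R$, and an integer $0\le q\le k^r$, it will hold if and only if $b=T^q(a)$.

Let $\mathrm{Path}$ abbreviate $y_0=a\wedge y_k=b\wedge\bigwedge_{i=1}^k y_i\in U$. Define $\Theta_1$ as
$$\exists y_0\dots y_k\ \Big[\mathrm{Path}\wedge\bigwedge_{i=1}^k\Big(\big(q<i\wedge y_i=y_{i-1}\big)\vee\big(q\ge i\wedge(y_i=2y_{i-1}\vee y_i=2y_{i-1}-1)\big)\Big)\Big].$$
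Exactly the first $q$ steps apply $T$, so $\Theta_1$ is correct.

For the induction step, put
$$q_i=\min\big(\max(q-(i-1)k^r,\,0),\,k^r\big),\qquad 1\le i\le k.$$
If $q$ is an integer with $0\le q\le k^{r+1}$, the $q_i$ are integers between $0$ and $k^r$ with sum $q$. The condition $q'=q_i$ is a Boolean combination of $O(1)$ linear atoms in $q$ and $q'$. Define $\Theta_{r+1}$ as
$$\exists y_0\dots y_k\ \Big[\mathrm{Path}\wedge\neg\,\exists a',b',c,q'\ \Big(\bigvee_{i=1}^k\big(a'=y_{i-1}\wedge b'=y_i\wedge q'=q_i\big)\wedge c\ne b'\wedge\Theta_r(a',c,q')\Big)\Big].$$
By induction, the negated part says that $y_i=T^{q_i}(y_{i-1})$ for all $i$. So $\Theta_{r+1}$ is correct, and it has $r+1$ blocks.

The formula $\Theta_r$ occurs only once in $\Theta_{r+1}$. Hence $\Theta_{\omega-1}$ has $O(k)$ atoms, each of length $O(\log k)$.

*The sentence.* Introduce a real variable for every input and gate of $C_z$, and variables $j_t,q_t,a_t,c_t$ for $t=1,2,3$. Let $\mathbf g$ be the list of all these variables.

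Let $\mathrm{Circ}$ state that the inputs are $0$ or $1$, that each gate obeys its truth table, and that $(j_t,q_t)$ is the index of the $t$-th variable of the output clause. This is a linear formula of length $\tilde O(n)$.

Let $\mathrm{False}_t$ state that the $t$-th literal is positive and $c_t<1/2$, or that it is negative and $c_t\ge1/2$. Consider the sentence
$$\exists x\in U^k\ \neg\,\exists\mathbf g\ \Big[\mathrm{Circ}\wedge\bigwedge_{t=1}^3\Big(\bigvee_{j<k}(j_t=j\wedge a_t=x_j)\ \wedge\ \Theta_{\omega-1}(a_t,c_t,q_t)\ \wedge\ \mathrm{False}_t\Big)\Big].$$
The formula after the negation holds if and only if the assignment encoded by $x$ falsifies some clause of $F_z$. So the sentence is true if and only if $z\in X$.

Give the three copies of $\Theta_{\omega-1}$ disjoint bound variables and pull out their blocks in parallel. Their first blocks join $\exists\mathbf g$. The resulting prenex sentence has $\omega$ blocks and starts with $\exists$. It has length $\tilde O(n)$ and is computed in time $\tilde O(n)$. ∎
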